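# Smooth compactifications of period domains over finite fields

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let $\Omega$ be a period domain over a finite field $k$, i.e., the semistable locus in a flag variety of a reductive $k$-group $G$. We show that $\Omega$ is the complement of a divisor with simple normal crossings in a smooth complete variety on which $G(k)$ acts. This variety comes from a smooth proper orbifold whose boundary has the Tits building as its dual complex. Homogeneous vector bundles extend canonically to the orbifold. Its coarse space need not be projective.

**Contents**

Introduction

1. The building and semistability
2. The family of degenerations and its stable quotient
3. Completeness and smoothness
4. Homogeneous bundles and the failure of projectivity

References

## Introduction

Period domains over a finite field $k$ were introduced by Rapoport [R] (see also [DOR]). They are obtained by deleting from a flag variety the points that are destabilized by some $k$-rational cocharacter. The basic example is Drinfeld's half-space, the complement of the rational hyperplanes in $\mathbb P^n$. Blowing up the rational linear subspaces, in order of increasing dimension, gives it a smooth compactification. The boundary has normal crossings, and its dual complex is the Tits building (see [I], [PS], [RTW]).

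The problem treated here is whether every period domain has such a compactification. Even the existence of a smooth one is at issue, since resolution of singularities is not available over $k$. The deleted set is in general a union of singular Schubert varieties, attached to all the rational parabolic subgroups at once. Orlik's determination of the cohomology of period domains [O] proceeds without a good compactification.

We solve the problem for all groups, flag types and characteristics. Period domains are special cases of the varieties $\Omega\subset Y$ of (1.2), where $G$ is semisimple and $Y$ is a smooth projective $G$-variety. An *orbifold* will mean a smooth algebraic stack with finite inertia and diagonalizable stabilizers that are generically trivial.

**Theorem.** *i) $\Omega$ is a dense open subset of a proper orbifold $\mathcal X$ with $G(k)$-action. The complement is a divisor with simple normal crossings, whose dual complex is the Tits building of $G$ over $k$. The coarse space $\overline\Omega$ of $\mathcal X$ is a normal complete variety.*

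*ii) There is a $G(k)$-equivariant projective morphism $\widetilde\Omega\to\overline\Omega$, an isomorphism over $\Omega$, such that $\widetilde\Omega$ is a smooth complete variety and $\widetilde\Omega-\Omega$ is a divisor with simple normal crossings.*

The closest earlier work that I know is that of van der Put and Voskuil [PV], on the analogous spaces for split groups over a local field. They glue torus quotients along the Bruhat–Tits building. They obtain properness under the hypothesis that, for a maximal torus, every semistable point is stable. The idea of selecting a degeneration by minimizing a convex function on a building comes from there, and from Kempf [Ke] and Rousseau [Ro].

That hypothesis fails for many period domains, e.g., for $\mathrm{Gr}(d,n)$ whenever $\gcd(d,n)>1$. The minimum is then not unique, and the glued space is not separated. We add to the function a small generic convex gauge on the building. This restores uniqueness, respects $G(k)$, and discards no point of $\Omega$.

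The space $\overline\Omega$ is in general not a blow-up of the flag variety. Indeed, for $\mathrm{Gr}(2,5)$ it is not projective (Proposition 4.2.1). I do not know whether every period domain has a smooth *projective* compactification.

Section 1 fixes notation and constructs the gauge. In Section 2 we assemble the rational degenerations of $Y$ into one fiber bundle over a toric variety, and define $\mathcal X$ as a stable quotient of it. The Theorem is proved in Section 3, part ii) by means of Bergh's destackification [Be]. Section 4 treats canonical extensions and the example just mentioned.

## 1. The building and semistability

**(1.1) Fundamentals.** Let $G$ be a non-trivial connected semisimple group over the finite field $k$. The letter $S$ always denotes a maximal $k$-split torus, and $\mathfrak a_S=X_*(S)\otimes\mathbb R$. For a cocharacter $\lambda$, put
$$P(\lambda)=\{g:\ \lambda(t)^{-1}g\,\lambda(t)\text{ extends over }t=0\}.$$
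This definition extends in the usual way to $\lambda\in\mathfrak a_S$.

The *vector building* $\mathcal B$ is the union of the spaces $\mathfrak a_S$, called *apartments*, with $a$ identified with $pap^{-1}$ for $p\in P(a)(k)$. It is the cone over the Tits building $\Delta$ (see [CLT], [Ro]). The complex $\Delta$ is finite. Its simplices $\sigma$, the empty one included, correspond to the parabolic $k$-subgroups $P_\sigma$. We regard a simplex as a subset of the set $\mathcal V$ of vertices.

A vertex $v$ in the apartment of $S$ determines a primitive cocharacter $\lambda_v=\lambda_{v,S}$ of $S$. Every point of $\mathcal B$ is uniquely a sum $\sum_{v\in\sigma}a_v\lambda_v$ with all $a_v>0$. A *frame* is a pair $c=(C,S)$, where $C$ is a chamber in the apartment of $S$; the $\lambda_v$ for $v\in C$ then form a basis of $\mathfrak a_S$. We use the following standard facts.

- **B1.** Any two simplices lie in a common apartment.
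- **B2.** If $\sigma$ lies in the apartments of $S$ and $S'$, then $S'=pSp^{-1}$ for some $p\in P_\sigma(k)$, and $\lambda_{v,S'}=p\lambda_{v,S}p^{-1}$ for $v\in\sigma$.
- **B3.** $G(k)$ is transitive on frames and preserves the types of vertices.

For $\sigma$ in the apartment of $S$, write $\lambda_\sigma(t)=\prod_{v\in\sigma}\lambda_v(t_v)$.

**Lemma 1.1.1.** *For $p\in P_\sigma(k)$, the mapping $t\mapsto\lambda_\sigma(t)^{-1}p\,\lambda_\sigma(t)$ extends to a morphism $\mathbb A^\sigma\to P_\sigma$. Its value at $t$ commutes with $\lambda_v$ whenever $t_v=0$.*

*Proof.* Embed $G$ in some $SL_n$, with $S$ diagonal. Each matrix entry of the mapping is a constant times a monomial in the $t_v$. Since $p\in P(\lambda_v)$ for all $v\in\sigma$, the exponents in a non-zero entry are non-negative. An entry that survives at $t_v=0$ has $\lambda_v$-weight zero. Finally, $P_\sigma$ is closed in the space of matrices. $\square$

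**(1.2) Period domains.** Let $E$ be a finite extension of $k$, and $M$ a representation of $G_E$. Let $Y$ be a smooth, geometrically connected, closed $G_E$-stable subvariety of the space $\mathbb P(M)$ of lines in $M$. From now on all schemes are over $E$, and points may take values in any extension field.

Given $y\in Y$, lift it to a vector, and decompose that as $\sum_\chi\tilde y_\chi$ under $S$. The *weights of $y$* are the $\chi$ with $\tilde y_\chi\ne0$. For $b\in\mathfrak a_S$, put
$$h(y,b)=\max\{\langle\chi,b\rangle:\ \chi\text{ a weight of }y\}.$$
The group $P(b)$ preserves the increasing filtration of $M$ by $b$-weights. Therefore
$$h(gy,gbg^{-1})=h(y,b)\quad(g\in G(k)),\qquad h(py,b)=h(y,b)\quad(p\in P(b)).\tag{1.2.1}$$
Define the open subset
$$\Omega=\{y\in Y:\ h(y,b)\ge0\text{ for all }S\text{ and all }b\in\mathfrak a_S\}.$$
We assume throughout that the generic point $\eta$ of $Y$ satisfies
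$$h(\eta,b)>0\quad\text{for all }b\neq0.\tag{1.2.2}$$

(1.2.3) *Example.* Let $Y$ be the flag variety of a conjugacy class $\mu$ of cocharacters of a reductive $k$-group, with reflex field $E$. Embed it by a power of the ample bundle defined by $\mu$ and an invariant inner product. By Totaro's criterion ([T]; see [O] and [DOR]), $\Omega$ is then the period domain of $\mu$.

Here we may take $G$ to be adjoint, and omit the $k$-simple factors on which $\mu$ is trivial, since they act trivially on $Y$. With that done, (1.2.2) holds. Indeed, a non-zero $b$ is non-trivial in every geometric factor of some $k$-simple factor. It therefore pairs positively with some extreme weight, and every extreme weight occurs in $\eta$.

**(1.3) A convex gauge.** Fix a frame $(C,S)$, and write $b=\sum_{v\in C}b_v\lambda_v$. Consider the hyperplanes $b_v=0$, and the hyperplanes $\chi=\chi'$ for distinct weights $\chi,\chi'$ of $M$. They cut $\mathfrak a_S$ into finitely many pointed rational cones, on each of which every function $h(y,\cdot)$ is linear. Let $R$ be the set of primitive cocharacters on the edges of these cones.

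Choose a rational linear form $\psi_C$ on $\mathfrak a_S$ that is strictly dominant for $C$ and satisfies
$$0<|\psi_C(b)|<1\quad\text{for all }b\in R.\tag{1.3.1}$$
Any small and general dominant form will do. Transport it to all frames by B3. The numbers $\psi_C(\lambda_v)$, $v\in C$, are positive and depend only on the type of $v$. So there is a function $\psi$ on $\mathcal B$, positive away from the origin, that equals $\psi_C$ on the cone over each chamber $C$.

For $\sigma$ in the apartment of $S$, let $C$ run over the chambers of that apartment that contain $\sigma$. Put
$$K(\sigma,C)=\Big\{\sum_{v\in C}b_v\lambda_v:\ b_v\ge0\text{ for }v\notin\sigma\Big\},\qquad \psi_\sigma=\max_{C\supseteq\sigma}\psi_C .$$
The cones $K(\sigma,C)$ are the Weyl chambers for the stabilizer of $\sigma$ in the relative Weyl group, so they cover $\mathfrak a_S$. By dominance, $\psi_\sigma=\psi_C$ on $K(\sigma,C)$. Three facts follow:

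- $\psi|_{\mathfrak a_S}=\psi_\emptyset$ is convex;
- $\psi_\sigma$ is the directional derivative of $\psi$ at any point of the open cone over $\sigma$;
- $\psi_\tau\ge\psi_\sigma$ whenever $\tau\subseteq\sigma$.

**Lemma 1.3.2.** *Let $y\in Y$, let $(C,S)$ be a frame, and let $\sigma\subseteq C$.*

*i) If $h(y,\cdot)+\psi_C\ge0$ on $K(\sigma,C)$, then it is positive on $K(\sigma,C)-\{0\}$.*

*ii) This positivity implies $h(y,\cdot)\ge0$ on $K(\sigma,C)$, and it is implied by $h(y,\cdot)>0$ on $K(\sigma,C)-\{0\}$.*

*iii) For $\sigma=\emptyset$, it is equivalent to $h(y,\cdot)\ge0$ on $K(\emptyset,C)$.*

*Proof.* Since $K(\sigma,C)$ is a union of cones of our subdivision, all the inequalities can be tested on $R\cap K(\sigma,C)$. There $h$ takes integer values, so i) and ii) follow from (1.3.1). For iii), note that $0<\psi_C<1$ on $R\cap K(\emptyset,C)$. $\square$

## 2. The family of degenerations and its stable quotient

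**(2.1) Construction.** Let $T=\mathbb G_m^{\mathcal V}$. Call $\{v:t_v=0\}$ the *support* of $t\in\mathbb A^{\mathcal V}$. Let $U$ be the open set of points whose support is a simplex of $\Delta$. It is a smooth toric variety, covered by the affine open sets
$$U_C=\{t:\ t_v\neq0\text{ for }v\notin C\}.$$
Each frame $c=(C,S)$ defines a homomorphism $\lambda_c:T\to S$, by $\lambda_c(t)=\prod_{v\in C}\lambda_{v,S}(t_v)$.

**Lemma 2.1.1.** *For frames $c=(C,S)$ and $c'=(C',S')$, the mapping $g_{c'c}(t)=\lambda_{c'}(t)^{-1}\lambda_c(t)$ extends to a morphism $U_C\cap U_{C'}\to G$.*

*Proof.* Let $\sigma=C\cap C'$. The coordinates $t_v$ with $v\notin\sigma$ are units on $U_C\cap U_{C'}$, so only the factors indexed by $\sigma$ matter. With $p$ as in B2, these contribute $p\cdot\lambda_\sigma(t)^{-1}p^{-1}\lambda_\sigma(t)$. Apply Lemma 1.1.1. $\square$

The $g_{c'c}$ satisfy the cocycle identity on $T$, hence everywhere. (They define the toric principal bundle attached, in the sense of Klyachko [Kl] and Kaveh–Manon [KM], to the identity mapping of $\mathcal B$.) Glue the spaces $Y\times U_C$, one for each frame $c$ and with coordinates $(y_c,t)$, by $y_{c'}=g_{c'c}(t)\,y_c$. We obtain a smooth proper morphism
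$$Z\to U$$
with fiber $Y$. Over $T$ it is identified with $Y\times T$ by the coordinate
$$x=\lambda_c(t)\,y_c,$$
which does not depend on $c$.

The torus $T$ acts on $Z$ by $s\cdot(y_c,t)=(\lambda_c(s)^{-1}y_c,\,st)$; this fixes $x$. The group $G(k)$ acts by permuting $\mathcal V$ and the frames, with $y_{gc}(gz)=g\,y_c(z)$. Together they give an action of $T\rtimes G(k)$.

**(2.2) Stable points.** Let $z\in Z$ have support $\sigma$, and let the apartment of $S$ contain $\sigma$. The points $y_{(C,S)}(z)$, for the chambers $C\supseteq\sigma$ of that apartment, differ by elements of $S$. They therefore have the same weights, and we may put
$$\delta_S(z,b)=h\big(y_{(C,S)}(z),b\big)+\psi_\sigma(b),\qquad b\in\mathfrak a_S.$$

(2.2.1) *Definition.* The point $z$ is *stable* if $\delta_S(z,b)>0$ for every such $S$ and every $b\ne0$. The set of stable points is denoted $Z^{st}$.

**Lemma 2.2.2.** *Let $C\supseteq\sigma$ and $b=\sum b_v\lambda_{v,S}\in K(\sigma,C)$. Then $\delta_S(z,b)$ depends only on $z$, $C$ and the numbers $b_v$, and not on the apartment containing $C$.*

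*Proof.* Let $S'=pSp^{-1}$ with $p\in P_C(k)$, so that $b$ is replaced by $pbp^{-1}$. The coordinates of $z$ in the two frames are related by $y'=p\,p_1y$. Here $p_1$ is the value at $t(z)$ of the extension of $\lambda_C(t)^{-1}p^{-1}\lambda_C(t)$.

By Lemma 1.1.1, $p_1$ lies in $P_C$ and commutes with $\lambda_v$ for $v\in\sigma$. As $b_v\ge0$ for $v\notin\sigma$, this gives $p_1\in P(b)$. By (1.2.1),
$$h(y',pbp^{-1})=h(p_1y,b)=h(y,b).$$
The term $\psi_\sigma(b)=\psi_C(b)$ is unchanged by construction. $\square$

**Proposition 2.2.3.** *i) $Z^{st}$ is open and is invariant under $T\rtimes G(k)$.*

*ii) Its part over $T$ is $\Omega\times T$.*

*iii) For every simplex $\sigma$, it contains points with support $\sigma$.*

*iv) $T$ acts on it with finite stabilizers.*

*Proof.* i) Invariance is clear from the formulas in (2.1). Let $z$ be stable, with support $\sigma$. Consider the points $z'$ such that

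- the support of $z'$ is contained in $\sigma$, and
- every weight of $y_c(z)$ is a weight of $y_c(z')$, for each of the finitely many frames $c=(C,S)$ with $C\supseteq\sigma$.

These form an open neighborhood of $z$. Take such a $z'$, with support $\tau$. Since $\psi_\tau\ge\psi_\sigma$, we have $\delta_S(z',\cdot)\ge\delta_S(z,\cdot)$ for every apartment that contains $\sigma$.

Now let $C'$ be any chamber containing $\tau$. By B1, some apartment contains both $C'$ and $\sigma$. In that apartment $\delta(z',\cdot)$ is positive on $K(\tau,C')-\{0\}$. By Lemma 2.2.2, the same holds in every apartment containing $C'$. As $C'$ was arbitrary, $z'$ is stable.

ii) Over $T$, the points $y_c$ and $x$ have the same weights. Apply Lemma 1.3.2, iii).

iii) The locus of support $\sigma$ is a $Y$-bundle over a torus orbit. At its generic point, each $y_c$ with $C\supseteq\sigma$ is generic in $Y$. Apply (1.2.2) and Lemma 1.3.2, ii).

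iv) The stabilizer of $z$ lies in $\mathbb G_m^\sigma$. If it were infinite, some cocharacter $b=\sum_{v\in\sigma}b_v\lambda_v\ne0$ would fix $y_c(z)$. Both $b$ and $-b$ lie in $K(\sigma,C)$, so we would have $\delta_S(z,b)+\delta_S(z,-b)=0$. This contradicts stability. $\square$

**(2.3) The quotient and its boundary.** Put
$$\mathcal X=[Z^{st}/T].$$
This is a smooth irreducible stack of finite type with $G(k)$-action. It contains $\Omega$ as a dense open substack.

**Proposition 2.3.1.** *$\mathcal X$ is covered by open substacks $[W/H]$, where $W$ is an affine subscheme of $Z^{st}$ and $H$ is a finite subgroup scheme of $T$. In particular, $\mathcal X$ is an orbifold. Its coarse space $\overline\Omega$ is a normal integral scheme of finite type, and $\mathcal X\to\overline\Omega$ is proper.*

*Proof.* Let $z\in Z^{st}$. In a chart $Y\times U_C$, the non-vanishing of a suitable eigen-coordinate of $y_c$ defines a $T$-stable affine neighborhood of $z$. The complement of $Z^{st}$ in it has a homogeneous ideal. So, after inverting one homogeneous function, we get a $T$-stable affine neighborhood $\operatorname{Spec}A\subseteq Z^{st}$.

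The stabilizer of $z$ is finite. Hence the degrees of the homogeneous functions not vanishing at $z$ generate a subgroup of finite index in $X^*(T)$. Choose such functions whose degrees form a basis of a subgroup $X^*(T/H)$ of finite index, and invert them too. They define an equivariant morphism $\operatorname{Spec}A\to T/H$. If $W$ is its fiber over $1$, then $[\operatorname{Spec}A/T]=[W/H]$.

This stack has finite inertia, and it is proper over its coarse space $W/H=\operatorname{Spec}A^T$. The ring $A^T$ is normal because $A$ is. These affine schemes form an open covering of the coarse space of $\mathcal X$. $\square$

Let $\mathcal D_v\subset\mathcal X$ be the divisor $t_v=0$, and let $\mathcal D=\bigcup_v\mathcal D_v=\mathcal X-\Omega$.

**Proposition 2.3.2.** *$\mathcal D$ has simple normal crossings. For $\sigma\subseteq\mathcal V$, the intersection $\bigcap_{v\in\sigma}\mathcal D_v$ is non-empty exactly when $\sigma$ is a simplex, and it is then geometrically irreducible. Thus the dual complex of $\mathcal D$ is $\Delta$.*

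*Proof.* The first assertion holds because $Z\to U$ is smooth. The locus in $U$ where $t_v=0$ for all $v\in\sigma$ is empty unless $\sigma$ is a simplex. When $\sigma$ is a simplex, that locus is open in a linear space, so its inverse image in $Z$ is geometrically irreducible. It meets $Z^{st}$ by Proposition 2.2.3, iii). $\square$

(2.3.3) *Remark.* Suppose that, for every $y\in Y$, the inequality $h(y,\cdot)\ge0$ on $\mathfrak a_S$ implies $h(y,\cdot)>0$ on $\mathfrak a_S-\{0\}$. This is the hypothesis of [PV]. By Lemma 1.3.2, ii), the term $\psi_\sigma$ can then be omitted from (2.2.1), so $\mathcal X$ does not depend on the gauge.

## 3. Completeness and smoothness

**(3.1) Main result.** We have not yet shown that $\overline\Omega$ is separated. By Propositions 2.3.1 and 2.3.2, part i) of the Theorem in the Introduction will follow from:

**Theorem 3.1.1.** *$\overline\Omega$ is proper over $E$.*

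**(3.2) The convex function of a point over a valued field.** Let $\mathcal O$ be a discrete valuation ring containing $E$, with fraction field $F$. We write $(F',\mathcal O')$ for a finite extension of $F$, together with a discrete valuation ring in it that dominates $\mathcal O$. The valuation is extended to $F'$ without renormalization, and $|\cdot|=e^{-\mathrm{val}}$. The lattice $M\otimes\mathcal O'$ defines a norm on $M\otimes F'$ that is invariant under $G(\mathcal O')$.

Fix $x\in\Omega(F)$ and a lift $\tilde x\in M\otimes F$. On each apartment put
$$f(a)=\max_\chi\big(\log\|\tilde x_\chi\|+\langle\chi,a\rangle\big).$$

A point $t\in T(F')\cap U(\mathcal O')$ determines a point
$$a(t)=\sum_v\mathrm{val}(t_v)\,\lambda_v\in\mathcal B.$$
Every rational point of $\mathcal B$ arises in this way, for a suitable $F'$. If $t\in U_C(\mathcal O')$ and $c=(C,S)$ is a frame, then in the apartment of $S$ we have
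$$f(a(t))=\log\|\lambda_c(t)^{-1}\tilde x\|.$$
By Lemma 2.1.1, the right-hand side does not depend on $c$. By continuity, $f$ is therefore a well-defined function on $\mathcal B$. Put
$$\Phi=f+\psi .$$
On every apartment, $\Phi$ is convex and rational piecewise affine.

As $Z\to U$ is proper, the point $(x,t)\in Z(F')$ extends uniquely to a point $z(t)\in Z(\mathcal O')$.

**Proposition 3.2.1.** *The function $\Phi$ attains its minimum on $\mathcal B$ at exactly one point, and that point is rational. The point $z(t)$ lies in $Z^{st}(\mathcal O')$ if and only if $a(t)$ is that point.*

*Proof.* Since $x\in\Omega$, we have $f(a)\ge h(x,a)-\mathrm{const}\ge-\mathrm{const}$. Since $\psi$ is proper, $\Phi$ attains a minimum. The set where it does so meets each apartment in a rational polyhedron, so it contains a rational point.

Now let $a=a(t)$, and let $z_0$ be the special point of $z(t)$. Its support $\sigma$ is the simplex whose open cone contains $a$. Take a frame $c=(C,S)$ with $C\supseteq\sigma$, and put $\tilde y=\lambda_c(t)^{-1}\tilde x$. For $b\in\mathfrak a_S$,
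$$f(a+b)=\max_\chi\big(\log\|\tilde y_\chi\|+\langle\chi,b\rangle\big).$$
The weights of $y_c(z_0)$ are exactly the $\chi$ for which $\|\tilde y_\chi\|$ is maximal. It follows, using (1.3), that the directional derivative of $\Phi$ at $a$ in the direction $b$ is $\delta_S(z_0,b)$.

If $a$ is a minimum, all these derivatives are non-negative. By Lemma 1.3.2, i), they are then positive for $b\ne0$. So $z_0$ is stable, and $z(t)\in Z^{st}(\mathcal O')$ because $Z^{st}$ is open.

Conversely, suppose that $z_0$ is stable. By convexity, $a$ is the unique minimum of $\Phi$ on every apartment that contains it. By B1, these apartments cover $\mathcal B$. So $a$ is the unique minimum on $\mathcal B$.

Applying both implications to a rational minimum proves the uniqueness assertion. $\square$

**(3.3) Proof of Theorem 3.1.1.** The scheme $\overline\Omega$ is integral and of finite type, and $\Omega$ is dense in it. By the valuative criterion, it is enough to show that each $x\in\Omega(F)$ extends to exactly one point of $\overline\Omega(\mathcal O)$.

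*Existence.* Choose $t$ so that $a(t)$ minimizes $\Phi$. By Proposition 3.2.1, $z(t)$ defines a point of $\overline\Omega(\mathcal O')$ extending $x$. It lies in an affine open set, and its coordinates there belong to $\mathcal O'\cap F=\mathcal O$.

*Uniqueness.* Suppose given two extensions. The morphisms $W\to W/H$ of Proposition 2.3.1 are finite and surjective. So both extensions lift to $Z^{st}(\mathcal O')$, for a suitable $\mathcal O'$. The generic points of the lifts lie over $x$, so the lifts are of the form $z(t)$ and $z(t')$.

Proposition 3.2.1 gives $a(t)=a(t')$. That is, $s=t'/t$ belongs to $T(\mathcal O')$. The points $s\cdot z(t)$ and $z(t')$ agree generically, and $Z$ is separated, so they are equal. The two extensions therefore coincide. $\square$

**(3.4) Removing the stabilizers.** We use the following form of Bergh's theorem. It holds in every characteristic and allows non-reduced stabilizers.

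**Theorem 3.4.1** [Be: Theorem 1.2]. *Let $\mathcal Y$ be an orbifold of finite type over a field, given with an ordered set of smooth divisors that have simple normal crossings. There is a finite sequence of blow-ups along smooth centers and of root constructions along divisors, with the following properties.*

*i) The final stack has smooth coarse space.*

*ii) The transforms of the given divisors, together with the exceptional divisors, induce on that coarse space a divisor with simple normal crossings.*

*iii) The sequence is functorial for smooth stabilizer-preserving morphisms that respect the ordered divisors.*

**Corollary 3.4.2.** *Part ii) of the Theorem in the Introduction holds.*

*Proof.* Two vertices of the same type never span an edge of $\Delta$. Hence, for each type, the union of the $\mathcal D_v$ of that type is a smooth $G(k)$-stable divisor. Order the types, apply Theorem 3.4.1 to $\mathcal X$ with these divisors, and let $\widetilde\Omega$ be the resulting coarse space.

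By functoriality, the sequence is $G(k)$-equivariant. It is also trivial over $\Omega$, since $\Omega\to\operatorname{Spec}E$ is smooth and stabilizer-preserving and $\Omega$ meets none of the divisors. So the divisor in ii) is exactly $\widetilde\Omega-\Omega$.

Root constructions do not change the coarse space, and blow-ups induce projective morphisms of coarse spaces. Thus $\widetilde\Omega$ is a scheme projective over $\overline\Omega$. It is complete by Theorem 3.1.1. $\square$

## 4. Homogeneous bundles and the failure of projectivity

**(4.1) Canonical extensions.** Let $\mathcal E$ be a $G$-equivariant vector bundle on $Y$. The gluing of (2.1) applies to its total space as well (compare [Z: §4] for toroidal compactifications). It produces a $T$-equivariant bundle on $Z$, hence a bundle $\mathcal E^{can}$ on $\mathcal X$ that extends $\mathcal E|_\Omega$. The functor $\mathcal E\mapsto\mathcal E^{can}$ is exact and commutes with tensor products.

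The analogue of Mumford's result for locally symmetric varieties [Mu] holds:

**Proposition 4.1.1.** *$(\Omega^1_Y)^{can}\simeq\Omega^1_{\mathcal X}(\log\mathcal D)$.*

*Proof.* On $Z^{st}$, with logarithmic poles along the divisors $t_v=0$, there is an equivariant exact sequence
$$0\to\bigoplus_v\mathcal O_{Z^{st}}\,\frac{dt_v}{t_v}\to\Omega^1_{Z^{st}}(\log)\to\Omega^1_{Z^{st}/U}\to0 .$$
The last term is the pullback of $(\Omega^1_Y)^{can}$. The pullback of $\Omega^1_{\mathcal X}(\log\mathcal D)$ is the kernel of the contraction $\Omega^1_{Z^{st}}(\log)\to(\operatorname{Lie}T)^*\otimes\mathcal O_{Z^{st}}$. This contraction is an isomorphism on the first term, so its kernel maps isomorphically onto the last. $\square$

**(4.2) Example: planes in five-space.** Let $k=\mathbb F_q$, $G=PGL_5$ and $Y=\mathrm{Gr}(2,5)$. Take the standard frame $(C,S)$. Its vertices are the subspaces $W_j=\langle e_1,\dots,e_j\rangle$, $1\le j\le4$, and $\lambda_{W_j}(t)$ multiplies the last $5-j$ coordinates by $t$.

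Represent $y\in Y$ by a $2\times5$ matrix, with columns $c_1,\dots,c_5$ and Plücker coordinates $p_{ij}$. The condition $h(y,\cdot)\ge0$ on $\mathfrak a_S$ says that any $i$ columns span a space of dimension at least $2i/5$. Equivalently, no column is zero and no three columns are proportional. The inequalities for $0<i<5$ are then strict, so (2.3.3) applies. By Lemma 2.2.2, these $y$ give exactly the stable points with support $C$.

**Proposition 4.2.1.** *In this example $\overline\Omega$ is not projective, for any $q$.*

*Proof.* We work over $\bar k$. In the closed stratum indexed by $C$, the equation $p_{12}=0$ defines a complete irreducible curve $\Gamma$.

Suppose that $\overline\Omega$ is projective. Take a general very ample divisor and sum its $G(k)$-translates. This gives an effective, ample, $G(k)$-invariant Cartier divisor $A$ that does not contain $\Gamma$. By invariance, $A$ contains no boundary divisor. Let $s\in H^0(Y,\mathcal O(n))$ define the closure in $Y$ of $A|_\Omega$.

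In the standard chart, set $t_v=1$ for $v\notin C$. The pullback of $A$ is then defined by
$$s(\lambda_C(t)y)\Big/\prod_{j=1}^4t_j^{m_j},$$
where $m_j$ is the order of the numerator in $t_j$. Its value $s_0(y)$ at $t=0$ is non-zero, because $A\not\supset\Gamma$. It is homogeneous of some degree $n_i$ in each column $c_i$, and
$$\sum_i n_i=2n,\qquad m_2=n_3+n_4+n_5 .$$

On the affine chart $\mathbb A^6\subset Y$ centered at $W_2$, the cocharacter $\lambda_{W_2}$ acts by scalar multiplication. So $m_2$ is the multiplicity of $s$ at the point $W_2$. By invariance, it is also the multiplicity of $s$ at every point of $\mathbb A^6(k)$.

On that chart $s$ is a non-zero polynomial of degree at most $2n$. The multiplicities of a non-zero polynomial of degree $d$ at the points of $k^6$ sum to at most $dq^5$ [DKSS]. Hence $m_2\le2n/q\le n$, which is to say
$$n_1+n_2\ge n .$$

Write $s_0$ as a combination of monomials of degree $n$ in the $p_{ij}$. If $n_1+n_2>n$, each monomial is divisible by $p_{12}$. Then $A\supset\Gamma$, which is false.

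So $n_1+n_2=n$. Each monomial not divisible by $p_{12}$ is then a product of factors $p_{ij}$ with $i\le2<j$. Over $\Gamma$ we have $c_2=\gamma c_1$ with $\gamma\ne0$, and so there
$$s_0=\mathrm{const}\cdot\gamma^{n_2}\,p_{13}^{n_3}\,p_{14}^{n_4}\,p_{15}^{n_5}.$$
The constant is non-zero because $A\not\supset\Gamma$. None of $p_{13},p_{14},p_{15}$ vanishes, because no three columns are proportional. Thus the ample divisor $A$ misses the complete curve $\Gamma$, a contradiction. $\square$
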